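\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}\newcommand{\one}{\mathbf 1}\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Unmixing a Boltzmann gas by an external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Boltzmann system for two species of hard spheres on the three-dimensional torus. The control is a potential with six Fourier modes, and it gives both species the same acceleration. We prove that if the masses are different, a state is approximately reachable in any prescribed time if and only if it has the same particle numbers as the initial state and no smaller entropy. In particular, every mixture can be separated with arbitrarily small entropy production. If the masses are equal, the system has a second Lyapunov functional. The species can then be separated if and only if their radii differ, and never reversibly. No smallness is assumed on the data.
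\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

We study a gas of hard spheres of two species, with masses $m_1,m_2>0$ and radii $r_1,r_2>0$. The pair of densities $f=(f_1,f_2)$ satisfies
\begin{equation}\label{0.1}
\p_tf_i+v\cdot\nabla_xf_i-\nabla_xU(t,x)\cdot\nabla_vf_i=Q_i(f),\qquad (x,v)\in\T^3\times\R^3,
\end{equation}
where
$$
Q_i(f)=\sum_{j=1}^2b_{ij}\int_{\R^3\times S^2}|z|\big(f_i(v')f_j(v_*')-f_i(v)f_j(v_*)\big)\dd\sigma\dd v_* .
$$
Here $b_{ij}=(r_i+r_j)^2/4$, $z=v_*-v$, and, with $\varrho=m_j/(m_i+m_j)$,
\begin{equation}\label{0.2}
v'=v+\varrho(z+|z|\sigma),\qquad v_*'=v+\varrho z-(1-\varrho)|z|\sigma .
\end{equation}
The potential $U$ is the control. Like gravity, it does not distinguish between the species. We take it piecewise constant in time, with values in
$$
\cH=\operatorname{span}\{\cos k\cdot x,\ \sin k\cdot x:\ k=(1,0,0),\,(0,1,0),\,(1,1,1)\}.
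$$

The phase space $X$ consists of the pairs of non-negative measurable functions bounded by some Gaussian $Ae^{-\beta|v|^2}$. A \emph{solution} on $[0,T]$ satisfies \eqref{0.1} along the characteristics and is bounded by one Gaussian on the whole interval. Solutions are unique, but their global existence for large data is not known. We say that $f^1$ is \emph{approximately reachable} from $f^0$ in time $T$ if for any $\e>0$ there are a control and a solution on $[0,T]$ with $f(0)=f^0$ and
$$
\int(1+|v|^2)\,|f(T)-f^1|\dd x\dd v<\e .
$$
Three functionals enter the result:
$$
N_i(f)=\int f_i,\qquad H(f)=\sum_i\int f_i\log f_i,\qquad J(f)=\int\frac{f_1f_2}{f_1+f_2}.
$$
The particle numbers $N=(N_1,N_2)$ are conserved, and the entropy $-H$ does not decrease. The quantity $J$ measures how much the species are mixed: it vanishes exactly when they occupy disjoint parts of $\T^3\times\R^3$.

The question is whether the second law is the only constraint. Can the entropy of mixing be recovered by a force that is blind to the species, without semipermeable membranes? And how does the answer change as the species become alike? The latter is the question behind the Gibbs paradox \cite{Gibbs}.

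\begin{mtheorem}
Let $T>0$ and $f^0,f^1\in X$, with $N_1(f^0),N_2(f^0)>0$.
\begin{itemize}
\item[a)] If $m_1\ne m_2$, then $f^1$ is approximately reachable from $f^0$ in time $T$ if and only if $N(f^1)=N(f^0)$ and $H(f^1)\le H(f^0)$.
\item[b)] If $m_1=m_2$, these two conditions remain necessary, and so is
\begin{equation}\label{0.3}
J(f^0)-J(f^1)\le\kappa\big(H(f^0)-H(f^1)\big),\qquad \kappa=\frac{(b_+-b_-)^2}{2b_-(b_++b_-)},
\end{equation}
where $b_+=\max b_{ij}$ and $b_-=\min b_{ij}$.
\item[c)] If $m_1=m_2$ and $r_1\neq r_2$, then states with arbitrarily small $J$ are approximately reachable from $f^0$ in time $T$.
\end{itemize}
\end{mtheorem}

In a) one may take for $f^1$ two pure gases in two halves of the torus, with the same total entropy as $f^0$. Thus any difference of masses, however small, allows a separation with arbitrarily small entropy production. For equal masses, separation costs at least $J(f^0)/\kappa$ in entropy. This cost is at least of order $(r_1-r_2)^{-2}$ as the radii approach each other, and for $r_1=r_2$ no decrease of $J$ is possible.

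For gases in equilibrium, the reversible separation by gravity is an argument of Rayleigh \cite{Ray}. In the axiomatic theory of Lieb and Yngvason \cite{LY99}, accessibility implies increase of entropy, but for mixing processes the converse requires further assumptions. In \cite{LY13} they show that an entropy characterising accessibility exists out of equilibrium if and only if any two states are \emph{comparable}, i.e., one is accessible from the other. They argue that this cannot be expected in general. The Main Theorem decides the question for \eqref{0.1}: any two states with the same positive particle numbers are comparable if and only if $m_1\ne m_2$. Indeed, if $m_1=m_2$, $J(f^0)>J(f^1)$, and $H(f^1)$ is slightly below $H(f^0)$, then neither state is reachable from the other.

We know of no published controllability theorem for a nonlinear Boltzmann system driven by an external force. Glass and Han-Kwan \cite{GHK} treat the Vlasov--Poisson system with a localised source. Basile, Benedetto, Bertini, and Heydecker \cite{BBBH} control the homogeneous Boltzmann equation by changing the collision rates. The closest result is due to Kazandjian, Pozzoli, and Sigalotti \cite{KPS}. They prove that, without collisions and with the same modes, the states approximately reachable in small time are the rearrangements of the initial one. Without collisions, both $H$ and $J$ are conserved.

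The use of large controls on short time intervals goes back to Jurdjevic and Kupka \cite{JK} and, for PDEs, to Agrachev and Sarychev \cite{AS}. In Section~\ref{S3} we apply to the Burgers equation the form of this method given by Nersesyan \cite{N}, with the trigonometric computation of Duca and Nersesyan \cite{DN}. In Section~\ref{S4}, the production of spatial transport by large gradients is taken from Beauchard and Pozzoli \cite{BP}, and the use of permutations of cubes and of local harmonic rotations from \cite{KPS}.

Here is an outline of the proof of a). The control can create very large gradient velocity fields. Collisions do not see them, by Galilean invariance. Using them, we carry out any rearrangement of the pair $(f_1,f_2)$ in negligible time and with negligibly many collisions. The intermediate states have defects of small measure and large amplitude, so we need a stability result that tolerates such defects. Next, by compressing a chosen part of the gas, we let it relax to equilibrium while the rest is frozen. The problem then becomes one about the joint distribution of the values of $(f_1,f_2)$. A Maxwellian takes its values on a curve
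\begin{equation}\label{0.4}
\gamma_p(s)=(e^{p+m_1s},e^{p+m_2s}),\qquad s\in\R,
\end{equation}
and it can absorb or emit a small amount of gas with values on this curve, producing entropy only at second order. When $m_1\ne m_2$, the composition varies along $\gamma_p$, and these exchanges connect all states with the same $N$ and $H$.

Two limitations should be stated. We have no bound on the size of the controls. For equal masses we decide when separation is possible, but we do not describe the whole reachable set.

Section~\ref{S1} deals with the Cauchy problem. In Section~\ref{S2} we derive the Main Theorem from five propositions, which are proved in Sections~\ref{S3}--\ref{S7}.

\subsection*{Notation}

$\T^3=\R^3/2\pi\mathbb Z^3$ and $\langle v\rangle=(1+|v|^2)^{1/2}$.

\noindent Inequalities between pairs are componentwise, and $|y|=|y_1|+|y_2|$ for a pair $y$.

\noindent $\|\cdot\|_1$ is the $L^1$ norm in $(x,v)$, or in $v$ for functions of $v$ alone.

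\noindent $E=m_i|v|^2$ for a particle of species $i$, and $W_\beta=(e^{-\beta m_1|v|^2},e^{-\beta m_2|v|^2})$.

\noindent $f^n\Rightarrow f$ means that the $f^n$ are bounded by a common Gaussian and $\|f^n-f\|_1\to0$.

\noindent $Z(f)=(N_1(f),N_2(f),H(f))$, $\cZ=(0,\infty)^2\times\R$, and $\ee=(0,0,1)$.

\noindent $C,c$ are positive constants that may change from line to line.

\section{Local well-posedness and stability}\label{S1}

Write $Q(f)=Q^+(f,f)-fL(f)$, where the gain term $Q^+$ is bilinear. Since $E'+E_*'=E+E_*$ in a collision,
\begin{equation}\label{1.1}
|Q^+(f,g)|+|fL(g)|\le C_\beta\langle v\rangle W_\beta\qquad\text{if }|f|,|g|\le W_\beta .
\end{equation}
If $f$ and $g$ are bounded by a given Gaussian, then for every $R\ge1$
$$
\|Q(f)-Q(g)\|_1\le C\|\langle v\rangle(f-g)\|_1\le CR\|f-g\|_1+Ce^{-cR^2}.
$$
Gronwall's inequality, followed by the limit $R\to\infty$, gives the next property and, in particular, uniqueness.
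\begin{itemize}
\item[(G)] Let $f^n$ and $g$ be bounded by a common Gaussian on $[0,T_n]$, where $T_n\le T$. If
$\|f^n(t)-g(t)\|_1\le\e_n+\int_0^t\|Q(f^n)-Q(g)\|_1\dd s$ with $\e_n\to0$, then $\sup_{t\le T_n}\|f^n(t)-g(t)\|_1\to0$.
\end{itemize}
Put $F_{ij}=f_i(v)f_j(v_*)$ and $F_{ij}'=f_i(v')f_j(v_*')$. We use the $H$-theorem in the form
\begin{equation}\label{1.2}
H(f(t))+\int_0^tD\dd s\le H(f(0)),\qquad D=\sum_{i,j}b_{ij}\int|z|\Big(\sqrt{F_{ij}'}-\sqrt{F_{ij}}\Big)^2,
\end{equation}
with integration over $x,v,v_*,\sigma$. For solutions that may vanish, one replaces $\log f_i$ by $\log(f_i+\e)$ in the classical computation and applies Fatou's lemma. The errors are $O(\e|\log\e|^C)$ because of the Gaussian bound.

The first lemma is a Young inequality of the kind found in \cite{ACG}. For a fixed pair of species and $\phi,\psi\ge0$, let $\Gamma(\phi,\psi)(v)=\int\phi(v')\psi(v_*')\dd\sigma\dd v_*$.

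\begin{lemma}\label{L1.1}
For any $\e\in(0,1]$,
$$
\Gamma(\phi,\psi)+\Gamma(\psi,\phi)\le C_\e\|\phi\|_1\|\psi\|_\infty+C\e\|\phi\|_\infty\|\psi\|_1 .
$$
\end{lemma}
\begin{proof}
Let $t=\sigma\cdot z/|z|$. By \eqref{0.2}, $|v'-v|=\ell_1(t)|z|$ and $|v_*'-v|=\ell_2(t)|z|$, where
$$
\ell_1^2=2\varrho^2(1+t),\qquad \ell_2^2\ge2\varrho(1-\varrho)(1-t).
$$
For an interval $I$, the image of the measure $\one_I(t)\dd z\dd\sigma$ under $v'-v$ is rotation invariant. Evaluating it on balls, we see that it equals $2\pi\int_I\ell_1^{-3}\dd t$ times the Lebesgue measure. The same holds for $v_*'-v$ and $\ell_2$. In $\Gamma(\phi,\psi)$, we integrate $\phi$ where $t\ge-1+\e$ and $\psi$ elsewhere, bounding the other factor by its supremum. In $\Gamma(\psi,\phi)$, we integrate $\phi$ where $t\le1-\e$ and $\psi$ elsewhere.
\end{proof}

As $|z|\le2\langle v'\rangle\langle v_*'\rangle$, it follows that, for functions of $v$ bounded by a given Gaussian and any $\e>0$,
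\begin{equation}\label{1.3}
\sup_v|Q^+(f,g)|\le\e+C_\e\min(\|f\|_1,\|g\|_1).
\end{equation}

Together with \eqref{0.1}, we consider the equation
\begin{equation}\label{1.4}
\p_tF+(a+\varsigma w)\cdot\nabla_xF-(\nabla a\,w)\cdot\nabla_wF=Q(F),
\end{equation}
where $a(t,x)$ is a gradient field, smooth in $x$ and piecewise smooth in $t$, and $\varsigma(t)\in\{0,\pm1\}$ is piecewise constant. Its characteristic flow preserves the Lebesgue measure. If
\begin{equation}\label{1.5}
\p_ta+(a\cdot\nabla)a=-\nabla U,
\end{equation}
then, by the Galilean invariance of $Q$, the substitution $F(t,x,w)=f(t,x,w+a(t,x))$ turns \eqref{0.1} into \eqref{1.4} with $\varsigma=1$. We denote by $F^{\rm free}$ the solution of \eqref{1.4} with $Q=0$ and the same initial value.

\begin{lemma}\label{L1.2}
For any $A,\beta,k,\Lambda>0$ there are $\tau_0,C>0$, locally uniform in $\beta$, with the following property. If $\tau\le\tau_0$, $\int_0^\tau\|\nabla a\|_\infty\dd t\le\Lambda$, and $0\le F(0)\le AW_\beta$, then \eqref{1.4} has a non-negative solution on $[0,\tau]$, and
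$$
F\le2AW_{\beta(t)},\qquad|F-F^{\rm free}|\le C\sqrt\tau\,W_{\beta(t)},
$$
where $\beta(t)=(\beta-kt)\exp\big(-2\int_0^t\|\nabla a\|_\infty\dd s\big)$.
\end{lemma}
\begin{proof}
Let $\tau\le\min(1,\beta/2k)$. Along a characteristic, $|w|$ stays comparable to its initial value $|w_0|$, and $\frac{\rm d}{{\rm d}t}\log W_{\beta(t)}\ge c|w_0|^2$. Hence $F^{\rm free}\le AW_{\beta(t)}$ and
$$
\int_0^t\langle w\rangle W_{\beta(s)}\dd s\le C\langle w_0\rangle\min(t,|w_0|^{-2})W_{\beta(t)}\le C\sqrt t\,W_{\beta(t)} .
$$
Replace $Q(F)$ by $Q^+(|F_\cdot|,|F_\cdot|)-FL(|F_\cdot|)$, where $|F_\cdot|=(|F_1|,|F_2|)$. By \eqref{1.1}, for small $\tau$ the Duhamel map is a contraction of the set $\{|F_i|\le2A(W_{\beta(t)})_i\}$ in the corresponding weighted supremum norm. Its fixed point satisfies $\dot F+FL(|F_\cdot|)\ge0$ along characteristics. It is therefore non-negative and solves \eqref{1.4}.
\end{proof}

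Let $B_tf$ be the solution at time $t$ of \eqref{0.1} with $U=0$ and initial value $f$, whenever it exists. In the next result the perturbation is small only in $L^1$, and its amplitude is arbitrary. The proof iterates the Duhamel formula twice, as in \cite{Guo,DHWY}.

\begin{proposition}\label{P1.3}
Assume that $g(t)=B_tg^0$ exists on $[0,T]$ and that $f^n_0\Rightarrow g^0$. Then, for large $n$, the solutions $f^n(t)=B_tf_0^n$ exist on $[0,T]$, are bounded by a common Gaussian, and converge to $g$ in $C([0,T],L^1)$.
\end{proposition}
\begin{proof}
{\it Step 1. A bootstrap assumption.} Choose $A,\beta$ such that $f_0^n\le AW_\beta$ and $g\le AW_\beta$. Put
$$
\mathcal Iq(t,x,v)=\int_0^tq(s,x-(t-s)v,v)\dd s .
$$
By \eqref{1.1}, there are $A_1,A_2\ge A$ such that
$$
AW_\beta+\mathcal IQ^+(g,g)\le A_1W_{\beta/2}=:V,\qquad AW_\beta+\mathcal IQ^+(V,V)\le A_2W_{\beta/4}.
$$
Let $\beta(t)=\frac\beta4(1-\frac t{2T})$. Let $[0,T_n]$ be the largest subinterval of $[0,T]$ on which $f^n$ exists and $f^n\le4A_2W_{\beta(t)}$. By (G), $\sup_{t\le T_n}\|f^n-g\|_1\to0$. We shall show that $f^n\le2A_2W_{\beta(t)}$ on $[0,T_n]$ for large $n$. Lemma~\ref{L1.2} then gives $T_n=T$.

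{\it Step 2. Velocity averages.} Let $q_n$ be the pair of absolute values of the components of $Q^+(f^n,f^n)-Q^+(g,g)$, and let $\rho_n=\int|f^n-g|\dd v$. The $q_n$ are bounded by a common Gaussian, and $q_n\le\e+C_\e\rho_n$ by \eqref{1.3}. For $\delta\le t-s\le T$, a change of variables gives
$$
\int_{|v|\le R}\rho_n(s,x-(t-s)v)\dd v\le C_{\delta,R}\|f^n(s)-g(s)\|_1 .
$$
The regions $t-s<\delta$ and $|v|>R$ are handled by the Gaussian bound. Therefore
$$
\sup_{t\le T_n,\,x}\int\mathcal Iq_n\dd v\to0 .
$$

{\it Step 3. Conclusion.} Dropping the loss term, we get $f^n\le V+\mathcal Iq_n$. By Step~2 and \eqref{1.3}, $Q^+(f^n,f^n)\le Q^+(V,V)+o(1)$ uniformly. Using the Duhamel formula again, we obtain $f^n\le A_2W_{\beta/4}+o(1)$. This proves the required bound on any fixed ball $|v|\le R$. For $|v|>R\ge1$, estimate \eqref{1.1} and the bootstrap assumption give
$$
f^n\le AW_\beta+CA_2^2\langle v\rangle\int_0^tW_{\beta(s)}\dd s\le\big(A+CA_2^2R^{-1}\big)W_{\beta(t)},
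$$
and it remains to take $R$ large.
\end{proof}

\section{Main result}\label{S2}

For $\varphi\in C^\infty(\T^3)$, define the \emph{kick} $K_\varphi f(x,v)=f(x,v-\nabla\varphi(x))$. A subset of $X\times\R_+$ is called \emph{closed} if it contains $(f,t)$ whenever it contains a sequence $(f^n,t_n)$ with $f^n\Rightarrow f$ and $t_n\to t$.

\begin{definition}
A closed set $\cA\subset X\times\R_+$ is \emph{admissible} if, together with $(f,t)$, it contains $(K_\varphi f,t)$ for every $\varphi$, and $(B_\tau f,t+\tau)$ whenever $B_\tau f$ exists. We write $f\xrightarrow\tau g$ if, for every $t$, any admissible set containing $(f,t)$ contains $(g,t+\tau)$. For $\tau=0$ we write $f\leadsto g$.
\end{definition}

These relations can be composed, and the times add up. They also pass to the limit: if $f\xrightarrow{\tau_n}g^n$, $g^n\Rightarrow g$, and $\tau_n\to\tau$, then $f\xrightarrow\tau g$. Their connection with the control problem is as follows.

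\begin{proposition}\label{P2.2}
If $f^0\xrightarrow tg$ for all $t\in[0,T]$, then $g$ is approximately reachable from $f^0$ in time $T$.
\end{proposition}

Let $\Pi=[0,\infty)^2\setminus\{0\}$. The \emph{spectrum} $\mu_f$ of a state $f$ is the image of the Lebesgue measure under $(f_1,f_2)$, restricted to $\Pi$. A \emph{profile} is a pair $\phi$ of non-negative functions of $v$ alone, bounded by a Gaussian. Its spectrum $\mu_\phi$ and its invariants $Z(\phi)$ are defined with the Lebesgue measure on $\R^3$. The quantities $Z$ and $J$ depend only on the spectrum, and linearly. For instance,
$$
Z(\mu)=\int\mathbf z\dd\mu,\qquad\mathbf z(y)=(y_1,\ y_2,\ y_1\log y_1+y_2\log y_2).
$$
Every spectrum belongs to the cone $\cM$ of measures on $\Pi$ with bounded support such that $\mu\{|y|>s\}\le C(1+|\log s|)^{3/2}$. Conversely, any $\mu\in\cM$ is the spectrum of a profile $\phi$: distribute the values $2^{-j-1}<|y|\le2^{-j}$ over successive spherical shells of the appropriate volumes. Hence it is also the spectrum of the state $\one_A(x)\phi(|A|^{1/3}v)$, for any $A\subset\T^3$ of positive measure.

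\begin{proposition}\label{P2.3}
If $f,g\in X$ have the same spectrum, then $f\leadsto g$.
\end{proposition}

Thus $\leadsto$ can be regarded as a relation on $\cM$. We write $\mu\prec\nu$ if $\theta\mu+\mu'\leadsto\theta\nu+\mu'$ for all $\theta>0$ and $\mu'\in\cM$. The relation $\prec$ is transitive, additive, and homogeneous.

A \emph{Maxwellian} is a profile $M_i=A_i\exp(-m_i|v-u|^2/2\vartheta)$ with $A_1,A_2,\vartheta>0$. Each $Z\in\cZ$ corresponds to exactly one Maxwellian with $u=0$, which depends smoothly on $Z$. We denote its spectrum by $[Z]$, so that $[\theta Z]=\theta[Z]$. If $\phi$ is a profile with $Z(\phi)\in\cZ$, then $M_\phi$ is the Maxwellian with the same particle numbers, total momentum, and total energy.

\begin{proposition}\label{P2.4}
Let $\phi$ be a profile with $Z(\phi)\in\cZ$. The equation $\p_t\phi=Q(\phi)$ has a global solution $\phi(t)$ issued from $\phi$. Moreover, $\mu_\phi\prec\mu_{\phi(t)}$ for all $t\ge0$, and $\mu_\phi\prec[Z(M_\phi)]$.
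\end{proposition}

For a bounded function $g$ with compact support in $\R$, let $\nu_{p,g}$ be the image of $g(s)\dd s$ under the map \eqref{0.4}.

\begin{proposition}\label{P2.5}
Assume that $m_1\ne m_2$, and let $\delta>0$.
\begin{itemize}
\item[(i)] If $\mu\in\cM$ is finite and $Z(\mu)\in\cZ$, then $\mu\prec[Z(\mu)-\delta\ee]$.
\item[(ii)] If $\nu$ is a finite sum of measures $\nu_{p,g}$ with $g\ge0$, and $Z_*\in\cZ$, then $[Z(\nu)+Z_*+\delta\ee]\prec\nu+[Z_*]$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{P2.6}
Assume that $m_1=m_2$.
\begin{itemize}
\item[(i)] Every solution of \eqref{0.1} satisfies $(\kappa H-J)(f(t))\le(\kappa H-J)(f(0))$.
\item[(ii)] If $r_1\ne r_2$, then for any $Z\in\cZ$ and $\e>0$ there is $\nu\in\cM$ such that $[Z]\prec\nu$ and $J(\nu)<\e$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
{\it Step 1. Necessary conditions.} With respect to the norm $\|\langle v\rangle^2\cdot\|_1$, the functionals $N$ and $J$ are continuous. The functional $H$ is lower semicontinuous, by Fatou's lemma applied to the non-negative integrand $f_i\log(f_i/M_i)-f_i+M_i$. Hence \eqref{1.2} and Proposition~\ref{P2.6}(i) give the necessity in a), as well as assertion b).

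{\it Step 2. From the initial state to equilibrium.} Let $m_1\ne m_2$. Put $\mu=\mu_{f^0}$, and let $\mu^\e$ be its restriction to $\{|y|>\e\}$. For small $\e$, Proposition~\ref{P2.5}(i) gives
$$
\mu\leadsto[Z(\mu^\e)-\e\ee]+(\mu-\mu^\e).
$$
We realise the first term by a Maxwellian on one half of the torus. We realise the second by $f'\one_{\{|f'|\le\e\}}$, where $f'$ is a fixed state with spectrum $\mu$ supported in the other half. As $\e\to0$, these states converge in the sense of $\Rightarrow$ to a state with spectrum $[Z(f^0)]$. By Proposition~\ref{P2.3}, $f^0\leadsto M$, where $M$ is the spatially uniform Maxwellian state at rest with $Z(M)=Z(f^0)$.

{\it Step 3. From equilibrium to the target.} Assume that $N(f^1)=N(f^0)$ and $H(f^1)\le H(f^0)$. Let $A_\e$ be the slab $\{2\pi(1-\e)\le x_1<2\pi\}$. Define $g^\e=0$ on $A_\e$ and
$$
g^\e(x,v)=f^1\big(x_1/(1-\e),x_2,x_3,v\big)\quad\text{for }0\le x_1<2\pi(1-\e).
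$$
Then $Z(g^\e)=(1-\e)Z(f^1)$. Since $m_1\ne m_2$, every point of $(0,\infty)^2$ has the form $\gamma_p(s)$. Perturbing step functions slightly, we can thus find $g^n\Rightarrow g^\e$ of the following type. Each $g^n$ vanishes outside finitely many boxes that do not meet $A_\e\times\R^3$. On each box it equals $\gamma_p(s+s'x_1)$, with constants $p,s$, and $s'>0$ depending on the box. Its spectrum is a finite sum of measures $\nu_{p,g}$ with $g\ge0$. Put
$$
Z^n=\big(N(f^0)-N(g^n),\ \e(H(f^1)-1)\big)\longrightarrow\e(Z(f^1)-\ee).
$$
Then $Z(M)-Z(g^n)-Z^n=\delta_n\ee$ with $\delta_n\to H(f^0)-H(f^1)+\e>0$. By Proposition~\ref{P2.5}(ii), $M\leadsto g^n+\one_{A_\e}M^n$ for large $n$, where $M^n$ is the centred Maxwellian with invariants $Z^n/|A_\e|$. Letting $n\to\infty$, we get $M\leadsto g^\e+\one_{A_\e}\bar M$, where $\bar M$ does not depend on $\e$. Letting $\e\to0$, we conclude that $M\leadsto f^1$.

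{\it Step 4. Controllability in time $T$.} We have $B_tM=M$ for all $t\ge0$. Therefore $f^0\leadsto M\xrightarrow tM\leadsto f^1$, and a) follows from Proposition~\ref{P2.2}.

Under the assumptions of c), Proposition~\ref{P2.4} applied to a profile with spectrum $\mu_{f^0}$ shows that $f^0\leadsto M$ for some uniform Maxwellian state $M$. Then $M\xrightarrow tM\leadsto g$, where $g$ has the spectrum given by Proposition~\ref{P2.6}(ii). We conclude by Proposition~\ref{P2.2} again.
\end{proof}

\section{Saturation and proof of Proposition~\ref{P2.2}}\label{S3}

We first control the Burgers equation \eqref{1.5}. Recall that, for $s\ge3$, its smooth solutions satisfy
\begin{equation}\label{3.1}
\tfrac{\rm d}{{\rm d}t}\|a\|_{H^s}\le C_s\|a\|_{H^s}^2+\|\nabla U\|_{H^s}.
\end{equation}
They stay smooth as long as the $H^3$ norm is bounded, and gradient fields remain gradients.

Let $\cE$ be the set of $\zeta\in C^\infty(\T^3)$ with the following property. For any smooth gradient field $a_0$, any $s\ge3$, and any $\e>0$, there are $\tau<\e$, an $\cH$-valued control, and a smooth solution of \eqref{1.5} on $[0,\tau]$ such that
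$$
a(0)=a_0,\qquad\|a(\tau)-a_0-\nabla\zeta\|_{H^s}<\e,\qquad\int_0^\tau\|a\|_{C^1}\dd t<\e .
$$

\begin{lemma}\label{L3.1}
$\cE=C^\infty(\T^3)$.
\end{lemma}
\begin{proof}
The set $\cE$ is closed in $C^\infty$ and contains the constants. It is stable under addition, because controls can be concatenated.

{\it Step 1. $\cH\subset\cE$.} Given $\zeta\in\cH$, apply $U=-\delta^{-1}\zeta$ on $[0,\delta]$. By \eqref{3.1}, $a$ is bounded in $H^{s+1}$ uniformly in small $\delta$. Hence $a(\delta)=a_0+\nabla\zeta+O(\delta)$ in $H^s$.

{\it Step 2. If $\R\zeta\subset\cE$, then $-\frac12|\nabla\zeta|^2\in\cE$.} First steer $a_0$ to a field $a_1$ that is $\delta$-close to $a_0+\delta^{-1/2}\nabla\zeta$ in $H^{s+2}$. Then take $U=0$ during a time $\delta$. On this interval, \eqref{3.1} gives $\|a\|_{H^{s+2}}\le C\delta^{-1/2}$, so that $\int\|a\|_{C^1}\dd t\le C\delta^{1/2}$. By the equation, $a=\delta^{-1/2}\nabla\zeta+O(1)$ in $H^{s+1}$. Using the equation once more, we get
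$$
a(\delta)=a_1-\tfrac12\nabla|\nabla\zeta|^2+O(\delta^{1/2})\quad\text{in }H^s .
$$
It remains to use that $-\delta^{-1/2}\zeta\in\cE$.

{\it Step 3. Saturation.} Let $\cK$ be the symmetric set of $k\in\mathbb Z^3$ such that $\cE$ contains all the functions $\lambda\cos(k\cdot x+\theta)$. For $k,l\in\cK$, put
$$
\zeta_1=\cos(k\cdot x+\theta)+\cos l\cdot x,\qquad\zeta_2=\sin(k\cdot x+\theta)-\sin l\cdot x .
$$
Then
$$
|\nabla\zeta_1|^2+|\nabla\zeta_2|^2=|k|^2+|l|^2-2(k\cdot l)\cos((k+l)\cdot x+\theta).
$$
As $\theta$ is arbitrary, Step~2 shows that $k+l\in\cK$ whenever $k\cdot l\ne0$. Let $b=(1,1,1)$. Then $nb\in\cK$ for all $n$. Write any $k\in\mathbb Z^3$ as $n_0b+n_1e_1+n_2e_2$. For large $n$ we can add $\pm e_1$ and $\pm e_2$ to $(n+n_0)b$ one at a time, and so $k+nb\in\cK$. Since $(k+nb)\cdot nb\ne0$, we get $k\in\cK$. Thus $\cE$ contains all trigonometric polynomials.
\end{proof}

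We shall often use the following elementary fact. If $\Phi_n,\Phi$ are measure-preserving bijections of $\T^3\times\R^3$ and $\Phi_n\to\Phi$ a.e., then $f\circ\Phi_n^{-1}\to f\circ\Phi^{-1}$ in $L^1$ for any integrable $f$.

\begin{proof}[Proof of Proposition~\ref{P2.2}]
Let $\cR$ be the set of all pairs $(f(t),t)$, where $f$ is a controlled solution issued from $f^0$. Let $\cA$ be the smallest closed set containing $\cR$.

{\it Step 1. $\cA$ is admissible.} Take $(f,t)\in\cR$ and a smooth $\varphi$. Lemma~\ref{L3.1} provides controls and solutions $a_n$ of \eqref{1.5} on $[0,\tau_n]$ such that
$$
a_n(0)=0,\qquad a_n(\tau_n)\to\nabla\varphi\ \text{uniformly},\qquad\tau_n+\int_0^{\tau_n}\|a_n\|_{C^1}\dd s\to0 .
$$
The characteristic flow of \eqref{1.4} at time $\tau_n$ then tends to the identity. By Lemma~\ref{L1.2}, the solution $F^n$ issued from $f$ exists for large $n$, and $F^n(\tau_n)\Rightarrow f$. In the original variables the final states converge to $K_\varphi f$. Hence $(K_\varphi f,t)\in\cA$.

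The set of $(f,t)\in\cA$ with $(K_\varphi f,t)\in\cA$ is closed and contains $\cR$, so it equals $\cA$. Likewise, consider the set of $(f,t)\in\cA$ for which $B_\tau f$ either does not exist or satisfies $(B_\tau f,t+\tau)\in\cA$. It contains $\cR$ and is closed by Proposition~\ref{P1.3}, so it also equals $\cA$.

{\it Step 2. Adjusting the time.} Consider the set of $(f,t)\in\cA$ with the following property: if $t<T$ and $B_{T-t}f$ exists, then it is approximately reachable from $f^0$ in time $T$. This set contains $\cR$. It is closed by Proposition~\ref{P1.3}, since every solution can be continued slightly beyond its final time. So it equals $\cA$. By hypothesis and Step~1, $(g,T-s)\in\cA$ for $s\in(0,T]$. Hence $B_sg$ is approximately reachable in time $T$ for small $s$. Finally, $B_sg\Rightarrow g$ as $s\to0$.
\end{proof}

\section{Proof of Proposition~\ref{P2.3}}\label{S4}

{\it Step 1. Lifts of gradient maps.} Let $\Psi=\mathrm{id}+\nabla\varphi$, where $\varphi$ is smooth and $I+\nabla^2\varphi>0$. Its \emph{lift} is the measure-preserving map
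$$
\hat\Psi(x,v)=(\Psi(x),D\Psi(x)^{-T}v).
$$
We claim that $f\leadsto f\circ\hat\Psi^{-1}$ for any $f\in X$. The maps $\mathrm{id}+s\nabla\varphi$, $s\in[0,1]$, are diffeomorphisms. Therefore \eqref{1.5} with $U=0$ has a smooth solution $\nabla\Sigma(s)$ on $[0,1]$ with $\Sigma(0)=\varphi$. Apply Lemma~\ref{L1.2} with $\varsigma=1$ and $a(t)=\delta^{-1}\nabla\Sigma(t/\delta)$ on $[0,\delta]$. The number $\Lambda$ does not depend on $\delta$, so for small $\delta$ the state
$$
F(\delta)=K_{-\Sigma(1)/\delta}\,B_\delta\,K_{\varphi/\delta}f
$$
exists. In the time $s=t/\delta$, the characteristics solve $x'=\nabla\Sigma+\delta w$, $w'=-\nabla^2\Sigma\,w$. Their flow at $s=1$ tends to $\hat\Psi$ as $\delta\to0$. Hence $F(\delta)\Rightarrow f\circ\hat\Psi^{-1}$, as claimed.

{\it Step 2. Permutations of cubes in space.} Divide $\T^3$ into cubes of side $\ell$. Let $\mathsf P$ permute them by translations, without changing the velocities. We show that $f\leadsto f\circ\mathsf P^{-1}$.

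Let $\psi$ be an increasing diffeomorphism of the circle such that $\psi-\mathrm{id}$ is $\ell$-periodic and odd with respect to the centres $c$ of the cells. Applied to each coordinate, it gives a map of the form considered in Step~1. Choose such maps $\psi_n$ with $\psi_n'\ge1/4$ and $\psi_n(c+s)=c+s/4$ for $|s|\le(1/2-1/n)\ell$. Their lifts multiply speeds by at most $4$. Letting $n\to\infty$, we obtain $f\leadsto f^\flat$, where $f^\flat(c+s/4,4v)=f(c+s,v)$ in the concentric cubes of side $\ell/4$, and $f^\flat=0$ elsewhere.

These small cubes are separated by corridors of width $3\ell/4$. Any permutation of them can thus be carried out by moving one cube at a time along a polygonal path that avoids the others, with a vertex of the grid as a temporary position. A short translation of one cube by a vector $q$ is produced by Step~1 with $\varphi=\chi(x)\,q\cdot(x-x_0)$. Here $x_0$ is the centre of this cube, and the cut-off $\chi$ equals $1$ near it and $0$ near the others. This gives $f^\flat\leadsto(f\circ\mathsf P^{-1})^\flat$.

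Finally, we expand the cubes by maps $\psi$ with $\psi(c+s)=c+4(1-1/n)s$ for $|s|\le\ell/8$. Their large distortion occurs only where the state vanishes. The resulting states therefore converge to $f\circ\mathsf P^{-1}$ in the sense of $\Rightarrow$.

{\it Step 3. Permutations of boxes in phase space.} Fix a grid of cubes $I$ in $\T^3$ and a grid of cubes $I'$ of side $h$ in $\R^3$, the latter with a vertex at the origin. Let $\pi$ permute finitely many boxes $I\times I'$ by translations. We show that $f\leadsto f\circ\pi^{-1}$.

Let $\mathsf C=[-\frac12,\frac12)^3$. Take $R\in2h\mathbb N$ so large that all the permuted boxes lie in $\Omega_R=\T^3\times R\mathsf C$. Subdivide the cubes $I$ into cells of side $\eta$. Write $x=c+\eta y$ and $v=Rw$, where $c$ is the centre of the cell and $y\in\mathsf C$.

The map $\mathsf K:(y,w)\mapsto(y,w-y)$ is a kick by a Lipschitz potential. Mollifying this potential, we get $g\leadsto g\circ\mathsf K^{-1}$ for every $g\in X$. Let $\mathsf D$ be the free transport during the time $\eta/R$, and put $\mathsf S=\mathsf{KDK}$. On $\Omega_R$ this map acts within each cell:
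$$
(y,w)\mapsto(y,w-y)\mapsto(w,w-y)\mapsto(w,-y).
$$
Hence $\mathsf S^4=\mathrm{id}$ a.e.\ on $\Omega_R$. Moreover, $\mathsf S\pi\mathsf S^{-1}$ coincides on $\Omega_R$ with a permutation $\mathsf P$ of spatial cubes of side $\eta h/R$, as in Step~2. The measure-preserving bijection $\Phi=\mathsf S^3\mathsf P\mathsf S$ thus equals $\pi$ on $\Omega_R$. Outside $\Omega_R$, its eight kicks change the velocity by at most $7R\le14|v|$. Consequently, $f\circ\Phi^{-1}\Rightarrow f\circ\pi^{-1}$ as $R\to\infty$, for any choice of $\eta=\eta(R)$.

Now replace each of the four transports $\mathsf D$ in $\Phi$ by $B_{\eta/R}$. All the intermediate Gaussian bounds are independent of $\eta$. A kick of any size, or an application of Lemma~\ref{L1.2} with $k=\beta$, reduces the exponent of such a bound by a factor of at most $2$. So for small $\eta$ we obtain a state $g$ such that
$$
f\xrightarrow{4\eta/R}g,\qquad|g-f\circ\Phi^{-1}|\le C_R\sqrt\eta\,W_{\beta'},
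$$
where $\beta'>0$ depends on neither $R$ nor $\eta$. It remains to let $R\to\infty$ with $\eta$ so small that $C_R\sqrt\eta\to0$.

{\it Step 4. Conclusion.} Suppose first that $f=g$ outside some $\Omega_R$, and that $f$ and $g$ have the same distribution on $\Omega_R$. Their averages over the boxes of a fine grid converge to them in $L^1(\Omega_R)$. The distributions of these two step functions are therefore close in the Kantorovich distance. By Birkhoff's theorem, an optimal coupling is given by a permutation of the boxes. Thus $f\circ\pi_n^{-1}\Rightarrow g$ for suitable permutations $\pi_n$, and $f\leadsto g$ by Step~3.

In general, the sets $S_f=\{|f|>\e\}$ and $S_g=\{|g|>\e\}$ are bounded and have the same measure. Put $f^\e=g$ on $S_g$ and $f^\e=f$ outside $S_f\cup S_g$. On $S_f\setminus S_g$, let $f^\e$ have the distribution that $f$ has on $S_g\setminus S_f$. By the previous case, $f\leadsto f^\e$. Moreover, $|f^\e|\le\max(|f|,|g|)$ and $|f^\e-g|\le2\e$. Hence $f^\e\Rightarrow g$, which completes the proof.\qed

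\section{Proof of Proposition~\ref{P2.4}}\label{S5}

For one species, uniform Gaussian bounds for the homogeneous equation are due to Bobylev \cite{Bob} and to Gamba, Panferov, and Villani \cite{GPV}. We give a proof for mixtures.

\begin{lemma}\label{L5.1}
If $Z(\phi)\in\cZ$, then the solution $\phi(t)$ of $\p_t\phi=Q(\phi)$ is global and is bounded by one Gaussian for all $t\ge0$. Moreover, $\phi(t_n)\Rightarrow M_\phi$ for some sequence $t_n\to\infty$.
\end{lemma}
\begin{proof}
Replace the kernel $|z|$ by $\min(|z|,n)$. By Lemma~\ref{L1.1}, the equation becomes an ODE in the space with norm $\|e^{\beta E}\phi\|_1+\|e^{\beta E/2}\phi\|_\infty$. We bound this norm uniformly in $n\ge1$ and $t$, for a suitable small $\beta$. The first assertion then follows from (G) as $n\to\infty$.

The particle numbers and the energy $e_0=\sum_i\int E\phi_i$ are conserved, and $H$ does not increase. So the family $\phi(t)$ is tight and uniformly integrable. For any $v$, a fixed fraction of the particles therefore lies in a fixed ball and at distance at least $c$ from $v$. This gives
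\begin{equation}\label{5.1}
L_i(\phi)\ge c\chi(E),\qquad\chi(E)=\min(\sqrt{1+E},n).
\end{equation}

{\it Step 1. Gaussian moments.} Let $\Psi=e^{\beta E}-1$, $Y=\sum_i\int\Psi\phi_i$, and $\theta(E)=\min(1,\beta E)$. Then $\frac12\theta e^{\beta E}\le\Psi\le\theta e^{\beta E}$. Conservation of energy in a collision gives
$$
\Psi'+\Psi_*'-\Psi-\Psi_*=\Psi\Psi_*-\Psi'\Psi_*' .
$$
The function $\int E'E_*'\dd\sigma$ is continuous, homogeneous in $(v,v_*)$, and positive away from the origin. Hence it is at least $c(E+E_*)^2$. As $\theta(E')\ge\theta(E+E_*)E'/(E+E_*)$, and similarly for $E_*'$, we obtain
$$
\int\Psi'\Psi_*'\dd\sigma\ge c\,\theta(E)^2e^{\beta E}.
$$
Combining this with \eqref{5.1} and $\min(|z|,n)\le C(\chi+\chi_*)$, we get
$$
\dot Y\le\sum_i\int\phi_i\,\chi\,\theta e^{\beta E}\,(C_0Y-c_0\theta)\dd v,
$$
where $C_0,c_0$ do not depend on $\beta$ or $n$. Put $E_0=12C_0e_0/c_0$. Choose $\beta\le1/E_0$ so small that the norm above is finite at $t=0$ and $Y(0)<6\beta e_0$. This is possible because $Y(0)/\beta\to e_0$ as $\beta\to0$.

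Suppose that $Y=6\beta e_0$ at some time. Then $C_0Y-c_0\theta\le-C_0Y$ for $E>E_0$. The integral of $\sum_i\phi_i\theta e^{\beta E}$ over $\{E\le E_0\}$ is at most $e\beta e_0$, and its integral over $\{E>E_0\}$ is at least $Y-e\beta e_0$. Since $\chi$ is non-decreasing,
$$
\dot Y\le C_0Y\chi(E_0)(2e-6)\beta e_0<0 .
$$
Thus $Y\le6\beta e_0$ for all times.

{\it Step 2. Pointwise bound.} Let $h_i=e^{\beta E/2}\phi_i$. By Step~1, $\|h\|_1\le C$. The Cauchy--Schwarz inequality and the uniform integrability of $\phi(t)$ give $\|h_i\one_{\{h_i>K\}}\|_1\le\omega(K)$, where $\omega(K)\to0$ as $K\to\infty$. By \eqref{5.1},
$$
\p_th_i\le\chi\Big(-ch_i+C\sum_j\Gamma(h_i,h_j)\Big).
$$
Splitting $h_i$ and $h_j$ at the level $K$ and applying Lemma~\ref{L1.1}, we find
$$
\Gamma(h_i,h_j)\le\big(C_\e\omega(K)+C\e\big)\|h\|_\infty+CK .
$$
For small $\e$ and then large $K$, this yields $\p_th_i\le\chi(-ch_i+\frac c2\|h\|_\infty+C')$. Hence $\|h\|_\infty$ is bounded uniformly in time.

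{\it Step 3. Relaxation.} By \eqref{1.2}, $D\to0$ along a sequence $t_n\to\infty$. Let $Q^+_{ii}-\phi_iL_{ii}$ be the part of $Q_i$ due to collisions within species $i$. By the Cauchy--Schwarz inequality it tends to $0$ in $L^1$ along $t_n$. The functions $L_{ii}$ are equicontinuous, locally bounded, and bounded below by a positive constant. The one-species hard-sphere gain term maps any family of functions bounded by a common Gaussian into a bounded subset of $H^1(\R^3)$; see \cite{Lions,BD}. Hence a subsequence of $\phi(t_n)$ converges in $L^1$, and $D=0$ for the limit.

By the classical description of equilibria, both components of the limit are Gaussians, and the collisions between the species force them to have the same mean velocity and temperature. By the conservation laws, the limit is $M_\phi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2.4}]
{\it Step 1. Collisions without transport.} Let $G(t,x,v)$ be a solution of $\p_tG=Q(G)$ on $[0,\tau]$, bounded by a Gaussian. We claim that
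\begin{equation}\label{5.2}
G(0)\xrightarrow\tau G(\tau).
\end{equation}
After subdividing the interval, we may assume that $\tau$ is smaller than the time $\tau_0$ of Lemma~\ref{L1.2}. Let $F^n$ be the solution of \eqref{1.4} issued from $G(0)$, with $a=0$ and with $\varsigma_n=1,-1,1,\dots$ on $2n$ equal subintervals. The reflection $\mathsf R:v\mapsto-v$ preserves spectra and commutes with $Q$, so
$$
F^n(\tau)=(\mathsf RB_{\tau/2n}\mathsf RB_{\tau/2n})^nG(0).
$$
By Proposition~\ref{P2.3}, $G(0)\xrightarrow\tau F^n(\tau)$. The free flow is $(x,v)\mapsto(x+v\int_0^t\varsigma_n,v)$, and it tends to the identity. Comparing the Duhamel formulas for $F^n$ and $G$, we see that (G) applies. Hence $F^n(\tau)\Rightarrow G(\tau)$, and \eqref{5.2} follows.

{\it Step 2. Compressing one part of the gas.} Let $\theta>0$ and $\mu'\in\cM$. Realise $\mu'$ by a state $f'$ supported in one half of the torus. For large $\lambda$, let $A_\lambda$ be a subset of the other half with measure $\theta\lambda^{-3}$. The state
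$$
G(0)=\one_{A_\lambda}(x)\,\phi(v/\lambda)+f'
$$
has spectrum $\theta\mu_\phi+\mu'$. The operator $Q$ has the scaling $Q(\phi(\cdot/\lambda))=\lambda^4Q(\phi)(\cdot/\lambda)$. Thus, for fixed $t$ and large $\lambda$, the equation $\p_tG=Q(G)$ is solvable up to the time $\tau=t\lambda^{-4}$, and
$$
G(\tau)=\one_{A_\lambda}(x)\,\phi(t,v/\lambda)+f'_\lambda .
$$
By Lemma~\ref{L1.2} with $a=0$ and $\varsigma=0$, we have $f_\lambda'\Rightarrow f'$ as $\lambda\to\infty$, and $f'_\lambda$ is supported in the first half.

Replacing $\lambda$ by a fixed $\lambda_0$ in the first term does not change the spectrum. We apply \eqref{5.2} and Proposition~\ref{P2.3}, and let $\lambda\to\infty$. This gives
$$
\theta\mu_\phi+\mu'\leadsto\theta\mu_{\phi(t)}+\mu' .
$$
Taking $t=t_n\to\infty$ and using Lemma~\ref{L5.1}, we obtain the last assertion.
\end{proof}

\section{Proof of Proposition~\ref{P2.5}}\label{S6}

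We may assume that $m_1<m_2$. In the volume coordinate $r=\frac{4\pi}3|v|^3$, a centred Maxwellian has the form
$$
M(r)=\gamma_p(\xi-cr^{2/3}),\qquad c>0,
$$
and the spectrum of a radial profile is the image of $\mathrm dr$. Computing the Gaussian integrals, we find that the invariants $Z=(N,H)$ of $M$ satisfy
\begin{equation}\label{6.1}
\xi=\frac1{m_2-m_1}\log\frac{m_2^{3/2}N_2}{m_1^{3/2}N_1},\qquad H=\big(p-\tfrac32\big)|N|+\Theta(N),
\end{equation}
where $\Theta(N)=(m_1N_1+m_2N_2)\xi$. In particular, $(N,p)$ are smooth coordinates on $\cZ$. We write $p(Z)$ and $\xi(Z)$ for the corresponding functions. Put
$$
d(y|\bar y)=\sum_i\Big(y_i\log\frac{y_i}{\bar y_i}-y_i+\bar y_i\Big),\qquad H(\phi|M)=\int d(\phi|M)\dd v .
$$

\begin{lemma}\label{L6.1}
If $Z(\phi)\in\cZ$ and $M$ is any Maxwellian, then $\mu_\phi\prec[Z(\phi)-\delta\ee]$ for all $\delta\ge H(\phi|M)$.
\end{lemma}
\begin{proof}
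The logarithm of a Maxwellian is a collision invariant. Hence
$$
H(\phi)-H(M_\phi)=H(\phi|M_\phi)=H(\phi|M)-H(M_\phi|M)\le\delta .
$$
By Proposition~\ref{P2.4}, it suffices to show that $[Z]\prec[Z-\delta'\ee]$ for all $\delta'\ge0$. The profiles $M(\lambda v_1,v_2/\lambda,v_3)$, $\lambda\ge1$, have the same spectrum as the centred Maxwellian $M$, and their energy increases continuously to infinity. We apply Proposition~\ref{P2.4} to them.
\end{proof}

The next lemma says that an exchange of gas along the curve $\gamma_p$ is reversible to first order.

\begin{lemma}\label{L6.2}
Let $Z$ vary in a compact subset of $\cZ$, and let $I$ be a compact interval lying strictly to the left of all the points $\xi(Z)$. There are $c,C>0$ with the following property. If $g$ is a real function supported in $I$, $\|g\|_\infty\le c$, and $\nu=\nu_{p(Z),g}$, then $[Z]+\nu\in\cM$ and
$$
[Z]+\nu\prec[Z+Z(\nu)-\delta\ee]\qquad\text{for all }\delta\ge C\|g\|_\infty^2 .
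$$
\end{lemma}
\begin{proof}
Let $M$ be the centred Maxwellian with invariants $Z$. The measure $\nu$ is the image under $M$ of a measure $\tilde g(r)\dd r$. Here $\tilde g$ is supported in a fixed compact subset of $(0,\infty)$, and $|\tilde g|\le C\|g\|_\infty\le\frac12$. Let $\mathsf T$ be the inverse of the map $r\mapsto r+\int_0^r\tilde g$. The profile $\phi=M\circ\mathsf T$ has spectrum $[Z]+\nu$. We have $\mathsf T(r)=r$ near $0$ and $|\mathsf T(r)-r|\le C\|g\|_\infty$ everywhere. Therefore $|\log(\phi_i/M_i)|\le C\|g\|_\infty$ and $H(\phi|M)\le C\|g\|_\infty^2$. We conclude by Lemma~\ref{L6.1}.
\end{proof}

\begin{lemma}\label{L6.3}
Let $\{Z^k\}$ and $\{\tilde Z^l\}$ be finite families in $\cZ$ such that $\sum\tilde Z^l=\sum Z^k-\delta\ee$ with $\delta>0$. Then $\sum[Z^k]\prec\sum[\tilde Z^l]$.
\end{lemma}
\begin{proof}
{\it Step 1. Each family lies on one curve.} Assume that $p(Z^k)$ does not depend on $k$ and that $p(\tilde Z^l)$ does not depend on $l$. Since $[Z]=[Z/2]+[Z/2]$, we may assume that both families have the same number $K$ of elements.

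For $t\in[0,1]$, interpolate linearly the particle numbers $N^k(t)$ of the $k$-th elements, and also the total value $H(t)$. Define $p(t)$ by
$$
H(t)=\big(p(t)-\tfrac32\big)\sum_k|N^k(t)|+\sum_k\Theta(N^k(t)).
$$
Let $Z^k(t)$ have the coordinates $(N^k(t),p(t))$. By \eqref{6.1}, these smooth paths join $Z^k$ to $\tilde Z^k$, and $\sum Z^k(t)=\sum Z^k-t\delta\ee$.

Choose an interval $I$ as in Lemma~\ref{L6.2} for all these paths. The three components of $\mathbf z(\gamma_p(s))$ are
$$
e^{p+m_1s},\qquad e^{p+m_2s},\qquad\sum_i(p+m_is)e^{p+m_is}.
$$
They are linearly independent on $I$, because $m_1\ne m_2$. Inverting their Gram matrix, we obtain a linear right inverse of the map $g\mapsto Z(\nu_{p,g})$, with values in $L^\infty(I)$, bounded locally uniformly in $p$. Apply it, with $p=p(t)$, to the vectors
$$
Z^k(t+h)-Z^k(t)+K^{-1}h\delta\,\ee ,
$$
whose sum is zero. We get functions $g^k$ with $\sum g^k=0$ and $\|g^k\|_\infty\le Ch$. For small $h$ we have $K^{-1}h\delta\ge C\|g^k\|_\infty^2$, uniformly in $t$. Lemma~\ref{L6.2} then gives
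$$
\sum_k[Z^k(t)]=\sum_k\big([Z^k(t)]+\nu_{p(t),g^k}\big)\prec\sum_k[Z^k(t+h)] .
$$
Finitely many such steps lead from $t=0$ to $t=1$.

{\it Step 2. General case.} Every $Z=(N,H)\in\cZ$ is a sum $Z'+Z''$ of two elements of $\cZ$ with $p(Z')=p(Z'')=0$. Indeed, by \eqref{6.1} we need to find $N'\in(0,N_1)\times(0,N_2)$ such that
$$
\Theta(N')+\Theta(N-N')=H+\tfrac32|N| .
$$
As $\e\to0$, the left-hand side tends to $-\infty$ for $N'=(N_1/2,\e)$ and to $+\infty$ for $N'=(\e,N_2/2)$. So a solution exists by continuity.

Decompose in this way each $Z^k-\delta'\ee$ and each $\tilde Z^l+\delta'\ee$, where $\delta'>0$ is small. By Step~1, we can pass from each $[Z^k]$ to its two parts, then from all the parts of the first family to all those of the second, and finally from the two parts of $\tilde Z^l+\delta'\ee$ to $[\tilde Z^l]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2.5}]
{\it Step 1. Absorption.} Let $\alpha\in\cM$ be finite, $\bar y\in(0,\infty)^2$, and $Z\in\cZ$. We claim that
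\begin{equation}\label{6.2}
[Z]+\alpha\prec[Z+Z(\alpha)-\delta\ee]\qquad\text{if }\delta>\int d(y|\bar y)\,\alpha(\mathrm dy).
\end{equation}
Choose a centred Maxwellian $M$ with $M(r_0)=\bar y$ for some $r_0>0$. Take its temperature so small that its invariants $Z_M$ satisfy $Z-Z_M\in\cZ$. Put $\ell=\alpha(\Pi)/n$. Let $\phi(r)=M(r)$ for $r<r_0$ and $\phi(r)=M(r-\ell)$ for $r>r_0+\ell$, and let $\phi$ have the distribution $\alpha/n$ on $(r_0,r_0+\ell)$. Then
$$
\mu_\phi=[Z_M]+\frac\alpha n,\qquad H(\phi|M)=\frac1n\int d(y|\bar y)\,\alpha(\mathrm dy)+O(n^{-2}).
$$
We now repeat the following cycle $n$ times. Split $[Z_M]$ off the current Maxwellian by Lemma~\ref{L6.3}. Let it absorb $\alpha/n$ by Lemma~\ref{L6.1}. Merge the result with the rest by Lemma~\ref{L6.3}. The particle numbers of the current Maxwellian do not decrease, so the splitting is always possible. The loss of $H$ in each use of Lemma~\ref{L6.3} can be made arbitrarily small. For large $n$ this proves \eqref{6.2}.

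{\it Step 2. Proof of (i).} By Proposition~\ref{P2.4}, $\mu\prec[Z(\mu)-\delta_0\ee]$ for some $\delta_0\ge0$. Apply this to the part $\theta\mu$ only, where $\theta>0$ is small. Divide the support of $\mu$ by a grid of squares of side $h$. If $\bar y$ is the upper right corner of a square, then $d(y|\bar y)\le2h$ on that square. Using \eqref{6.2}, we absorb successively the restrictions of $(1-\theta)\mu$ to the squares. The total loss of $H$ can be taken to be any number larger than $\theta\delta_0+2h\mu(\Pi)$. For small $\theta$ and $h$, it can therefore be taken equal to $\delta$.

{\it Step 3. Proof of (ii).} By induction, it is enough to consider one measure $\nu=\nu_{p,g}$. Choose $Z_M\in\cZ$ such that $p(Z_M)=p$, the point $\xi(Z_M)$ lies to the right of the support of $g$, and $Z_*-Z_M\in\cZ$. Lemma~\ref{L6.2} applied to $-g/n$ gives, for large $n$,
$$
[Z_M]=\Big([Z_M]-\frac\nu n\Big)+\frac\nu n\prec\Big[Z_M-\frac{Z(\nu)}n-\frac C{n^2}\,\ee\Big]+\frac\nu n .
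$$
Starting from $[Z(\nu)+Z_*+\delta\ee]$, we repeat this $n$ times, splitting and merging by Lemma~\ref{L6.3} as in Step~1. The particle numbers of the current Maxwellian never fall below those of $Z_*$. The total loss of $H$ can be any number larger than $C/n$, so it can be taken equal to $\delta$.
\end{proof}

\section{Proof of Proposition~\ref{P2.6}}\label{S7}

{\it Step 1. Proof of (i).} Let $c=f_1/(f_1+f_2)$, with $c=0$ where $f=0$. The partial derivatives of the integrand of $J$ are $\psi_1=(1-c)^2$ and $\psi_2=c^2$. Put $\Psi_{ij}=\psi_i(v)+\psi_j(v_*)$. The chain rule applies along characteristics, since $\dot f=0$ a.e.\ on the set where $f=0$. After symmetrisation it gives
$$
\frac{\rm d}{{\rm d}t}J=-\frac14\sum_{i,j}b_{ij}\int|z|\,(F_{ij}'-F_{ij})(\Psi_{ij}'-\Psi_{ij}).
$$
Because $m_1=m_2$, the velocities $v',v_*'$ do not depend on $(i,j)$. We can therefore estimate the sum pointwise. Put
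$$
S=\sum_{i,j}(F_{ij}+F'_{ij}),\qquad\Delta^2=(c-c')^2+(c_*-c_*')^2,\qquad\mathfrak h^2=\sum_{i,j}\Big(\sqrt{F'_{ij}}-\sqrt{F_{ij}}\Big)^2 .
$$
The identity $c(1-c')^2+(1-c)c'^2=c(1-c)+(c-c')^2$ shows that
$$
-\sum_{i,j}(F_{ij}'-F_{ij})(\Psi_{ij}'-\Psi_{ij})=S\Delta^2 .
$$
Moreover, $|\Psi_{ij}'-\Psi_{ij}|\le2\sqrt2\,\Delta$ and $\sum|F'_{ij}-F_{ij}|\le\sqrt{2S}\,\mathfrak h$. Let $b=(b_++b_-)/2$ and $\delta=(b_+-b_-)/2$, so that $|b_{ij}-b|\le\delta$. Then
$$
-\sum_{i,j}b_{ij}(F_{ij}'-F_{ij})(\Psi_{ij}'-\Psi_{ij})\ge bS\Delta^2-4\delta\,\mathfrak h\sqrt S\,\Delta\ge-\frac{4\delta^2}b\,\mathfrak h^2 .
$$
Hence $\frac{\rm d}{{\rm d}t}J\ge-\delta^2(bb_-)^{-1}D=-\kappa D$. Combining this with \eqref{1.2}, we obtain (i).

{\it Step 2. One stage of separation.} Assume that $r_1>r_2$, so that $b_{1j}>b_{2j}$ for $j=1,2$. Fix an anisotropic Gaussian $G$ of unit mass. Let $Q_0$ be the one-species collision operator with coefficient $1$. As $G$ is not an equilibrium, $Q_0(G)\ne0$. Since $\int Q_0(G)=0$, both the set $\mathcal O=\{Q_0(G)>0\}$ and its complement have positive measure.

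Let $\phi(t)$ be the homogeneous solution issued from $(c_1G,c_2G)$, where $c_1=c$ and $c_2=1-c$. It is positive. Put
$$
\Lambda(t)=\int_{\mathcal O}\big(c_2\phi_1(t)-c_1\phi_2(t)\big)\dd v .
$$
Then $\Lambda(0)=0$ and
$$
\Lambda'(0)=c_1c_2\sum_j(b_{1j}-b_{2j})c_j\int_{\mathcal O}Q_0(G)\dd v>0 .
$$
By Lemma~\ref{L1.2}, $\Lambda'(t)=\Lambda'(0)+O(\sqrt t)$ uniformly in $c$. Hence, given $\e'>0$, there are $t,\lambda>0$ such that $\Lambda(t)\ge\lambda$ for all $c\in[\e',1-\e']$.

We use Proposition~\ref{P2.4} to pass to $\phi(t)$, and then to relax $\phi(t)\one_{\mathcal O}$ and $\phi(t)\one_{\mathcal O^c}$ separately. This gives two Maxwellians, with total particle numbers $n$ and $1-n$ and with compositions $c'$ and $c''$ independent of $v$. They satisfy $nc'+(1-n)c''=c$ and $n(c'-c)=\Lambda(t)$. The new value of $J$ is
$$
c(1-c)-n(c'-c)^2-(1-n)(c''-c)^2\le c(1-c)-\lambda^2 .
$$

{\it Step 3. Proof of (ii).} Any Maxwellian of composition $c$ has the same spectrum as $A(c_1G,c_2G)(v/\ell)$ for suitable $A,\ell>0$. These two parameters only rescale the time in the homogeneous equation. By Step~2, a Maxwellian of composition $c\in[\e',1-\e']$ can thus be replaced by two Maxwellians, with a decrease of $J$ by at least $\lambda^2$ per particle.

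Starting from $[Z]$, apply this repeatedly to all the Maxwellians whose composition lies in $[\e',1-\e']$. The other ones contribute at most $\e'|N|$ to $J$. So, as long as $J\ge2\e'|N|$, the Maxwellians being treated contain at least $\e'|N|$ particles, and each round decreases $J$ by at least $\lambda^2\e'|N|$. After finitely many rounds we have $J<2\e'|N|$. Taking $\e'$ small completes the proof.\qed

\end{document}
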